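\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\sD}{\mathsf D}
\newcommand{\sT}{\mathsf T}
\newcommand{\sR}{\mathsf R}
\newcommand{\sm}{\mathsf m}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title{Eigenvalue density correlations of Wigner matrices\\ at microscopic resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

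\begin{document}
\maketitle

\begin{abstract}
We compute the connected two-point function of a real symmetric or complex Hermitian Wigner matrix in the bulk, for test functions on the scale of the eigenvalue spacing and at every separation from zero to order one. He and Knowles found this function after an average over $N^\tau$ eigenvalues, which erases its oscillations. We remove the average, under the same assumptions on the entries and with a smaller error. In the complex case the sine-kernel oscillations persist on all mesoscopic scales, and at macroscopic separation their amplitude depends on the fourth cumulant. We also prove fixed-energy universality of all correlation functions with the optimal error $O(1/N)$. The proof rests on a closed linear equation, valid to all orders in $1/N$, for each correlation function along an interpolation to the Gaussian ensemble.
\end{abstract}

\section{Introduction}

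\subsection{The two-point function}
Consider an $N\times N$ Wigner matrix $H$ with eigenvalues $\lambda_i$ and limiting density $\varrho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$. Its correlation functions are the measures
\[
\rho_n(\varphi)=\E F_\varphi(H),\qquad F_\varphi(H)=\sum_{i_1,\dots,i_n\text{ distinct}}\varphi(\lambda_{i_1},\dots,\lambda_{i_n}),
\]
and its connected two-point function is $p=\rho_2-\rho_1\otimes\rho_1$. Let $p_E(u,v)$ be $p$ written in the coordinates $u=N\varrho(E)(x-E)$, $v=N\varrho(E)(y-E)$. Bulk universality says that $p_E(u,v)$ tends weakly to $Y_\beta(u-v)$. Here $\beta=1$ for real and $\beta=2$ for complex matrices, and with $s(u)=\sin(\pi u)/(\pi u)$,
\[
Y_2(u)=-s(u)^2,\qquad Y_1(u)=-s(u)^2-s'(|u|)\int_{|u|}^\infty s .
\]
Both functions decay like $u^{-2}$ and oscillate with period one. For $Y_1$, repeated integration by parts gives
\begin{equation}\label{Y1}
Y_1(u)=-\frac1{\pi^2u^2}+\re\big(a_0(u)+a_1(u)e^{2\pi\ii u}\big),\qquad a_j^{(m)}(u)=O(u^{-4-m})\quad(u\ge1).
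\end{equation}

He and Knowles \cite{HK} asked whether this description survives when $u-v$ grows like a power of $N$. They tested $p_E$ against functions varying on a scale of at least $N^\tau$, and obtained an explicit non-oscillating formula with error
\begin{equation}\label{HKerror}
O\big(|u-v|^{-5}+N^{-2}|u-v|^{-1}\big).
\end{equation}
Such test functions cannot detect the oscillations, which for $\beta=2$ are as large as the mean. Here we allow test functions on the scale of a single spacing.

\subsection{Results}
We work with the same matrices as \cite{HK}.

\begin{definition}\label{wigner}
A \emph{Wigner matrix} is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix whose entries $H_{ab}$, $a\le b$, are independent and centred, with $\E|\sqrt NH_{ab}|^k\le C_k$ for all $k$. We require $\E H_{aa}^2=2/(\beta N)$ and, for $a\ne b$, $\E|H_{ab}|^2=1/N$. If $\beta=2$ we also require $\E H_{ab}^2=0$ for $a\neq b$.
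\end{definition}

The entries may be discrete and need not be identically distributed. Their law enters the result through
\[
s_3=\sum_a\E H_{aa}^3=O(N^{-1/2}),\qquad s_4=\sum_{a\ne b}\Big(\E|H_{ab}|^4-\frac{1+2/\beta}{N^2}\Big)=O(1),
\]
which we combine into the polynomial
\[
\Lambda(q_1,\dots,q_4)=\frac{s_4}4\,(q_2^2+q_4)+\frac{s_3}6\,(q_1^3+3q_1q_2+2q_3).
\]
For $x=2\cos\theta$ with $0<\theta<\pi$, put
\begin{gather*}
\kappa=2\sin\theta,\qquad z=(2\ii\sin k\theta)_{k=1}^4,\qquad c=(k\cos k\theta)_{k=1}^4,\\
\Phi=\pi N\int_x^2\varrho,\qquad \Psi=\Phi+\frac{s_4}4\sin4\theta+\frac{s_3}3\sin3\theta+\mathbf 1_{\beta=1}\Big(\frac\pi4-\frac\theta2\Big).
\end{gather*}
A tilde means evaluation at $y$ instead of $x$, and $d_\pm=2\sin\frac{\theta\pm\tilde\theta}2$. Define $\Upsilon_\beta(x,y)$ by
\begin{equation}\label{Upsilon}
\pi^2\kappa\tilde\kappa\,\Upsilon_\beta=-\frac1\beta\Big(\frac1{d_-^2}+\frac1{d_+^2}\Big)+\Theta+\Xi_\beta,
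\end{equation}
where
\[
\Theta=c\cdot\nabla^2\Lambda(0)\,\tilde c=2s_4\cos2\theta\cos2\tilde\theta+s_3(\cos\theta\cos2\tilde\theta+\cos2\theta\cos\tilde\theta).
\]
In the real case,
\[
\Xi_1=\kappa\tilde\kappa\,\Psi'(x)\Psi'(y)\Big(Y_1(u)+\frac1{\pi^2u^2}\Big),\qquad u=\frac{\Psi-\tilde\Psi}\pi .
\]
In the complex case,
\begin{align*}
\Xi_2&=\frac12\re\sum_\pm e^{2\ii(\Phi\pm\tilde\Phi)}\bigg[\Big(\frac1{\kappa\tilde\kappa}\mp\frac1{d_\pm^2}\Big)e^{\Lambda(z\pm\tilde z)}-\frac{e^{\Lambda(z)+\Lambda(\pm\tilde z)}}{\kappa\tilde\kappa}\bigg]+\Xi_0(x,y)+\Xi_0(y,x),\\
\Xi_0(x,y)&=\re\bigg(e^{2\ii\Phi+\Lambda(z)}\bigg[\frac{\ii}{x-y}-\frac{\tilde c\cdot(\nabla\Lambda(z)-\nabla\Lambda(0))}\kappa\bigg]\bigg).
\end{align*}
The singularities at $x=y$ cancel in \eqref{Upsilon}. Fix $0<\tau<1$ and let $I=[-2+\tau,2-\tau]$.

\begin{theorem}\label{main}
Let $H$ be a Wigner matrix. Let $\varphi\in C_c^\infty(I^2)$ satisfy $\|\partial^\alpha\varphi\|_\infty\le A_\alpha N^{|\alpha|}$ for all multi-indices $\alpha$, and let $\mathcal U$ be the $1/N$-neighbourhood of its support. Then, for large $N$,
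\[
\bigg|\,p(\varphi)-\int\Upsilon_\beta\,\varphi\dd x\dd y\,\bigg|\le C\int_{\mathcal U}\frac{\dd x\dd y}{1+N|x-y|}.
\]
The constant depends only on $\tau$, $(A_\alpha)$ and $(C_k)$.
\end{theorem}

The same method gives the rate of convergence of all local correlation functions. Let $\rho_n^{\rm sine}$ be the $n$-point function of the GOE or GUE bulk limit with unit density.

\begin{theorem}\label{rate}
Let $H$ be a Wigner matrix, $n\ge1$, and $f$ a Schwartz function on $\R^n$. Uniformly in $E\in I$,
\[
\E\sum_{i_1,\dots,i_n\ \mathrm{distinct}}f\big(N\varrho(E)(\lambda_{i_1}-E),\dots,N\varrho(E)(\lambda_{i_n}-E)\big)=\int f\rho_n^{\rm sine}+O\Big(\frac1N\Big).
\]
\end{theorem}

Some comments on these statements follow.
\begin{enumerate}
\item In the normalization of $p_E$, the error in Theorem \ref{main} is $O(N^{-2}(1+|u-v|)^{-1})$. This is the second term of \eqref{HKerror} alone, and it holds down to $u=v$.
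\item Theorem \ref{main} contains the main theorem of \cite{HK}. On windows of width at least $N^{-1+\tau}$ the oscillating terms integrate to a negligible amount. The first two terms of \eqref{Upsilon} give the terms of order $(u-v)^{-2}$ and $N^{-2}$ found there, and $\Xi_1$ gives the term of order $(u-v)^{-4}$.
\item For $\beta=2$ we have
\[
\Upsilon_2=-\frac{\sin^2(\Psi-\tilde\Psi)}{\pi^2(x-y)^2}+O\big(|x-y|^{-1}\big).
\]
So, after unfolding, the sine-kernel formula holds with its oscillations whenever $|x-y|\ll1$. At macroscopic separation the amplitude of this oscillation is not universal: it involves the factor $\exp(-s_4(\sin2\theta-\sin2\tilde\theta)^2)$. Three further frequencies then contribute at the same order.
\item For $\beta=1$, the unfolded function $Y_1$ describes $p_E$ up to $O(N^{-2})$ at all separations. Its oscillations exceed the error term as long as $|u-v|\ll N^{2/3}$.
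\item The rate in Theorem \ref{rate} cannot be improved, even for $n=1$ and Gaussian $H$; see \eqref{sigma}.
\end{enumerate}

We now turn to earlier work. The closest is \cite{HK}, which to our knowledge has remained the most precise result on $p$ at mesoscopic separation. Macroscopic covariances go back to \cite{KKP}. For later refinements on linear statistics and on the spectral form factor, see \cite{BH,LS,CES}. (The bibliography of \cite{Zh2} lists a 2026 work entitled \emph{Universality of spectral form factors}, which we have not seen.) Oscillating two-point functions at large separation were derived in the physics literature, by Br\'ezin and Zee \cite{BZ} for unitarily invariant ensembles and by Andreev and Altshuler \cite{AA} for disordered systems.

On the microscopic scale, fixed-energy universality was proved in \cite{BEYY}, and with an error $N^{-c}$ for some small $c>0$ in \cite{LSY}. Bourgade and Huang \cite{BoH} recently gave a proof by loop equations. Edelman, Guionnet and P\'ech\'e \cite{EGP} studied the $1/N$ correction to the density for complex Gaussian-divisible matrices. The best rate we know of for general bulk statistics is Zhang's $N^{-1/2+\varepsilon}$ \cite{Zh}, which concerns a single gap and entries supported on sufficiently many points. He conjectures the rate $N^{-1+\varepsilon}$ for gaps of generalized Wigner matrices. Theorem \ref{rate} is the analogue for correlation functions; it does not settle that conjecture. None of these rates suffices for Theorem \ref{main}, which requires a precision of up to $N^{-3}$ for a microscopic observable.

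\subsection*{Conventions}
The parameter $N$ is large. Constants in $O(\cdot)$ and $\lesssim$ may depend on anything declared fixed or bounded, including degrees of polynomials. They do not depend on $N$, on energies, or on the time $t$ below. We write $\Delta=1+N|x-y|$.

\section{Outline of the proof}

Let $W$ be an independent GOE or GUE matrix, and set
\[
H_t=tH+\sqrt{1-t^2}\,W,\qquad 0\le t\le1 .
\]
Each $H_t$ is a Wigner matrix. A subscript $t$ refers to $H_t$. For example, $\Lambda_t$ is $\Lambda$ with $(s_3,s_4)$ replaced by $(t^3s_3,t^4s_4)$.

A \emph{test function at} $E\in I^n$ is a function $\varphi(x)=N^nf(N(x-E))$ with $f$ in the Schwartz space. Bounds involving $\varphi$ are understood to be proportional to a Schwartz seminorm of $f$ of bounded order. For a distribution $\nu$ we write $\nu=O_E(\varepsilon)$ if $\nu(\varphi)=O(\varepsilon)$ for all test functions at $E$. Such bounds multiply under tensor products.

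Define polynomials $U_k$ by $U_{k-1}(2\cos\theta)=\sin k\theta/\sin\theta$, and vector fields
\[
V_k=\frac1N\sum_{j=1}^nU_{k-1}(x_j)\,\partial_{x_j},\qquad k\ge1 .
\]
These act boundedly on test functions at $E$. A \emph{transport polynomial of size $\varepsilon$} is a linear combination of non-empty words in the $V_k$, of bounded length and with bounded indices, whose coefficients are $O(\varepsilon)$. Commutators $[V_j,V_k]$ have size $1/N$, so the order of factors in $\Lambda(V)=\Lambda(V_1,\dots,V_4)$ will not matter. A star denotes the transpose.

\begin{theorem}\label{evolution}
Fix $D$ and $n_0$. There is a transport polynomial $M_t$, whose coefficients are polynomials in $t$, such that for all $n\le n_0$, $E\in I^n$ and $t\in[0,1)$,
\[
\partial_t\rho_{n,t}=M_t^*\rho_{n,t}+O_E(N^{-D}).
\]
Moreover, $M_t-(\partial_t\Lambda_t)(V)$ has size $1/N$.
\end{theorem}

Thus each correlation function solves a closed equation. The cumulant expansion \cite{KKP,HK} writes $\partial_t\rho_{n,t}(\varphi)$ as the expectation of a constant-coefficient differential operator applied to $F_\varphi$. On the microscopic scale resolvent entries are not small, so the gain of $(N\eta)^{-1}$ per expansion that drives \cite{HK} is lost. We use two other identities instead.

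The first expresses the invariance of $F_\varphi$ under conjugation, and replaces an operator by its Haar average. The second is a loop equation in the spirit of \cite{Joh,BFG}, and replaces an invariant operator by a word in the $V_k$. Each leaves a remainder of the same form that is smaller by $N^{-1/2}$, so they can be iterated. The gain from odd indices that we use for the third cumulant has counterparts in \cite{HK,SX}.

To leading order $M_t=t^3s_4(V_2^2+V_4)$, which is a diffusion in the direction of dilations plus a drift. If $s_4<0$, as for Bernoulli entries, this is a backward heat equation. To obtain stability we show that $\rho_n$ has essentially bounded frequencies under microscopic dilations. For this we first write $\rho_n$, by Richardson extrapolation, as a combination of correlation functions of Gaussian-divisible matrices. This plays the role of the reverse heat flow of \cite{EPRSY}, but needs no smoothness of the entries. We then use a complex shift with logarithmic profile, following McBryan and Spencer \cite{MS}. That mesoscopic fluctuations smooth out the dependence on the energy is also the mechanism in \cite{BEYY}.

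It remains to check that $\Upsilon_\beta$ solves the equation approximately and has the right value at $t=0$.

Section \ref{prelim} collects tools, and Section \ref{secevol} proves Theorem \ref{evolution}. Section \ref{secmain} proves Theorems \ref{main} and \ref{rate} assuming two propositions, which are established in Sections \ref{sechigh} and \ref{secgauss}.

\section{Preliminaries}\label{prelim}

Let $G(w)=(H-w)^{-1}$ and $\Gamma(H)=1+\sup_{x\in\R}\max_{a,b}|G_{ab}(x+\ii/N)|\le N+1$. We need only the following consequences of the local semicircle law.

\begin{proposition}[\cite{EYY,BK}]\label{locallaw}
Fix $\varepsilon,D>0$. With probability $1-O(N^{-D})$, a Wigner matrix satisfies $\|H\|\le3$ and $\Gamma(H)\le N^\varepsilon$, and every interval of length $\ell\ge N^{-9/10}$ contains at most $N\ell$ eigenvalues.
\end{proposition}

We also use the deterministic bound $|G_{ab}(x+\ii v/N)|\le\Gamma/|v|$ for $0<|v|\le1$ \cite[Section 10]{BK}.

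Call a smooth function $F$ of the matrix \emph{admissible with exponent $C_0$} if its derivatives in the entries satisfy
\[
|\partial^\alpha F(H)|\le C_\alpha N^{C_0}\big(\Gamma(H)+\max|H_{ab}|\big)^{C_\alpha}
\]
for all $\alpha$. The exponent $C_0$ does not depend on $\alpha$. This class is closed under differentiation and under multiplication by entries.

\begin{lemma}
If $\varphi$ is a test function at $E\in I^n$, then $F_\varphi$ is admissible with exponent $n$.
\end{lemma}
\begin{proof}
By inclusion--exclusion it suffices to treat sums over unrestricted indices. The Helffer--Sj\"ostrand formula in each variable writes such a sum as
\[
N^n\int g(w)\prod_j\frac1N\tr G(E_j+w_j/N)\dd^2w_1\cdots\dd^2w_n .
\]
For any fixed $m$ we can take $g$ supported in $\{|\im w_j|\le1\}$, with $|g|\lesssim\prod_j|\im w_j|^{m+1}(1+|w_j|)^{-2}$. A derivative of order $k\le m$ of the $j$th factor is $O((\Gamma/|\im w_j|)^{k+1})$.
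\end{proof}

We describe differential operators by polynomials in a matrix $X$ of the same symmetry class as $H$. Define $P(\partial)$, acting on $H$, and $\sD_{ab}$, acting on $X$, by
\[
P(\partial)e^{\tr XH}=P(X)e^{\tr XH},\qquad \sD_{ab}e^{\tr XH}=H_{ab}e^{\tr XH}.
\]
Let $\partial_{ab}$ be the operator with $P=X_{ab}$. The derivative in a direction $Z$ is then $\sum_{a,b}Z_{ab}\partial_{ba}$. We write $\langle P,F\rangle=\E\,P(\partial)F(H_t)$.

Let $\|P\|$ be the sum of the absolute values of the coefficients of $P$ as a polynomial in the entries of $X$. Let $\|P\|_{\rm loc}$ be the maximum over $a$ of the same sum restricted to monomials containing the index $a$. All polynomials will have bounded degree. By Proposition \ref{locallaw},
\begin{equation}\label{apriori}
|\langle P,F_\varphi\rangle|\lesssim N^{n+1}\|P\|.
\end{equation}

Let $r!\,\cL_r(X)$ be the $r$th cumulant of $\tr XH$. By independence, $\cL_r$ is a sum over $a\le b$ of polynomials in $X_{ab},X_{ba}$ with coefficients $O(N^{-r/2})$. Hence
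\[
\|\cL_r\|\lesssim N^{2-r/2},\qquad\|\cL_r\|_{\rm loc}\lesssim N^{1-r/2}.
\]
Definition \ref{wigner} gives $\cL_2=\tr X^2/(\beta N)$. We put
\[
\hat X=\sD\cL_2=\frac{2X}{\beta N},\qquad q_k=\frac\beta2\tr\hat X^k,\qquad\cL=\sum_{r=3}^Lt^r\cL_r .
\]
The sign $\simeq$ denotes equality up to $O(N^{-D})$, for any prescribed $D$, provided that the truncation order $L$ is large enough. The order $L$ is chosen afresh at each use.

\begin{lemma}[Cumulant expansion]
For admissible $F$ and $t<1$,
\begin{align}
\E\,(H_t)_{ab}F(H_t)&\simeq\langle\hat X_{ab}+\sD_{ab}\cL,F\rangle,\label{cumulant}\\
\partial_t\langle1,F\rangle&\simeq\langle\partial_t\cL,F\rangle.\label{flow}
\end{align}
\end{lemma}
\begin{proof}
By the relation between moments and cumulants, \eqref{cumulant} is exact when $F$ is a polynomial of degree less than $L$ in the entry $h=(H_t)_{ab}$ and its conjugate. In general, expand $F$ around $h=0$. The remainder is bounded by a sum of terms $N^{-j/2}\,\E|h|^{L+1-j}\sup|\partial^LF|$ with $0\le j\le L$, where the supremum is over matrices in which $h$ is multiplied by a number in $[0,1]$.

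By a resolvent expansion, this operation at most doubles $\Gamma$ when $|h|\Gamma\le1/8$, and we always have $\Gamma\le N+1$. Proposition \ref{locallaw} therefore bounds the remainder by $O(N^{C_0+1-L/2})$.

For \eqref{flow}, write $\partial_tF(H_t)=\sum_{a,b}(H-t(1-t^2)^{-1/2}W)_{ab}\,\partial_{ba}F(H_t)$. Expand in $H_{ab}$ in the same way, and integrate by parts in $W_{ab}$. Since $\sum X_{ba}\sD_{ab}\cL_r=r\cL_r$, the two contributions are $\sum_{r\ge2}rt^{r-1}\cL_r$ and $-2t\cL_2$.
\end{proof}

\section{The evolution equation: proof of Theorem \ref{evolution}}\label{secevol}

\subsection{Rotations}
Let $\bar P$ be the average of $P(OXO^*)$ over Haar-distributed $O\in\mathrm{SO}(N)$ for $\beta=1$, or $O\in\mathrm U(N)$ for $\beta=2$. It is a symmetric function of the eigenvalues of $X$.

\begin{lemma}\label{rotation}
There is a bilinear map $(P,Q)\mapsto\sT_QP$, with values in polynomials without constant term, such that
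\begin{gather}
\|\bar P\|\lesssim\|P\|,\qquad\|\sT_QP\|\lesssim\|Q\|_{\rm loc}\|P\|,\label{Tbound}\\
\overline{\sT_QP}=\overline{PQ}-\bar P\bar Q,\qquad\sT_{Q^2}P=2Q\,\sT_QP,\label{Tavg}\\
\langle P,F_\varphi\rangle\simeq\langle\bar P+\sT_\cL P,F_\varphi\rangle.\label{Tid}
\end{gather}
\end{lemma}
\begin{proof}
Let $e_{ab}$ be the matrix units. Let $e$ run over the basis of the Lie algebra formed by $e_{ab}-e_{ba}$ for $a<b$ and, if $\beta=2$, also by $\ii(e_{ab}+e_{ba})$ for $a<b$ and $\sqrt2\,\ii e_{aa}$. Let $\cX_e$ be the derivative in the direction $[e,X]$, and let $\mathcal C=-\sum_e\cX_e^2$ be the Casimir operator.

A monomial is annihilated by $\cX_e$ unless it shares an index with $e$. Hence
\begin{equation}\label{Xbounds}
\sum_e\|\cX_eP\|\lesssim N\|P\|,\qquad\|\mathcal CP\|\lesssim N\|P\|,\qquad\|\cX_eQ\|\lesssim\|Q\|_{\rm loc}.
\end{equation}
On the irreducible representation of highest weight $\mu$, the operator $\mathcal C$ equals $\sum_i\mu_i(\mu_i+N-2i)$ for $\beta=1$, and $2\sum_i\mu_i(\mu_i+N+1-2i)$ for $\beta=2$ \cite{GW}. Polynomials of degree at most $d$ contain only weights with $\sum|\mu_i|\le2d$. On this space $\mathcal C$ is therefore diagonalizable, its kernel consists of the invariants, and it has a bounded number of distinct non-zero eigenvalues $\gamma$, all of order $N$.

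It follows that $\bar P=\prod_\gamma(1-\mathcal C/\gamma)P$. Expanding the product and using \eqref{Xbounds}, we get $\|\bar P\|\lesssim\|P\|$ and
\[
P-\bar P=\mathcal C\mathcal KP,\qquad\|\mathcal KP\|\lesssim\|P\|/N,
\]
where $\mathcal K$ is a polynomial in $\mathcal C$. Define
\[
\sT_QP=\sum_e(\cX_e\mathcal KP)(\cX_eQ).
\]
Then \eqref{Tbound} follows from \eqref{Xbounds}. The identities \eqref{Tavg} follow from $\overline{\cX_eP}=0$ and the Leibniz rule.

Since $F_\varphi$ is invariant under conjugation,
\[
\sum_{a,b}[e,H]_{ab}\,\partial_{ba}P(\partial)F_\varphi=(\cX_eP)(\partial)F_\varphi .
\]
Evaluate at $H_t$ and apply \eqref{cumulant}. We have $\tr([e,\hat X+\sD\cL]X)=-\cX_e\cL$, so
\[
\langle\cX_eP+P\,\cX_e\cL,F_\varphi\rangle\simeq0 .
\]
Replacing $P$ by $\cX_e\mathcal KP$ and summing over $e$ gives \eqref{Tid}.
\end{proof}

\subsection{Transport}
Let $\cA$ be the part of $\cL_3$ involving off-diagonal entries. Averaging over diagonal sign matrices shows the following \emph{parity rule}: a monomial in which some index occurs an odd number of times has Haar average zero. Thus
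\begin{equation}\label{A}
\bar\cA=0,\qquad\|\cA\|\lesssim N^{1/2},\qquad\|\cA\|_{\rm loc}\lesssim N^{-1/2},\qquad\|\cL-t^3\cA\|_{\rm loc}\lesssim N^{-1}.
\end{equation}

\begin{lemma}\label{transport}
For bounded $k$ we have
\[
\langle q_kP,F_\varphi\rangle\simeq\langle P,F_{V_k\varphi}\rangle-\langle\sR_kP,F_\varphi\rangle,
\]
where $\sR_kP$ has no constant term and $\|\sR_kP\|\lesssim N^{-1/2}\|P\|$. If $P$ is invariant, then $\|\overline{\sR_kP}\|\lesssim N^{-1}\|P\|$.
\end{lemma}
\begin{proof}
The identity $P(\partial)H_{ab}=H_{ab}P(\partial)+(\sD_{ab}P)(\partial)$ and \eqref{cumulant} give
\[
\langle P,H_{ab}F\rangle\simeq\langle\mathsf H_{ab}P,F\rangle,\qquad\mathsf H=\hat X+\sD+(\sD\cL).
\]
We let $\mathsf H$ act on matrices of polynomials by $(\mathsf HZ)_{ab}=\sum_i\mathsf H_{ai}Z_{ib}$. First-order perturbation theory gives $F_{V_k\varphi}=N^{-1}\sum_{a,b}U_{k-1}(H)_{ab}\partial_{ba}F_\varphi$. Removing the factors of $H$ one at a time, we obtain
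\begin{equation}\label{loop}
\langle P,F_{V_k\varphi}\rangle\simeq\Big\langle\frac1N\tr\big(X\,U_{k-1}(\mathsf H)(P\mathbf 1)\big),F_\varphi\Big\rangle .
\end{equation}
Define $q_kP+\sR_kP$ to be the polynomial on the right.

Put $\|Z\|_*=N^{-1}\sum_{a,b}\|Z_{ab}\|$. Then $\|N^{-1}\tr XZ\|\le\|Z\|_*$. Each row of $\hat X^j$ has total norm $O(1)$, and each monomial is annihilated by all but boundedly many $\sD_{ab}$. Therefore
\[
\|\hat XZ\|_*+\|\sD Z\|_*\lesssim\|Z\|_*,\qquad\|(\sD Q)Z\|_*\lesssim\|Q\|_{\rm loc}\|Z\|_*,\qquad\|(\sD P)\hat X^j\|_*\lesssim\|P\|/N .
\]
For $j\ge1$, direct differentiation gives
\[
\sD\hat X^j=\hat X^{j-1}+\frac1N\sum_{l=1}^{j-1}(\tr\hat X^l)\hat X^{j-1-l}+\frac{(2/\beta-1)j}N\hat X^{j-1}.
\]
Consequently, for $j\ge0$,
\[
(\hat X+\sD)(P\hat X^j)=P(\hat X^{j+1}+\mathbf 1_{j\ge1}\hat X^{j-1})+O(\|P\|/N)
\]
in the norm $\|\cdot\|_*$. This is the recursion $xU_j=U_{j+1}+\mathbf 1_{j\ge1}U_{j-1}$. By induction,
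\[
U_{k-1}(\hat X+\sD)(P\mathbf 1)=P\hat X^{k-1}+O(\|P\|/N),
\]
and the main term contributes $q_kP$ to \eqref{loop}.

By \eqref{A}, $\sR_kP$ thus equals, up to $O(\|P\|/N)$, the sum of the terms in which one factor $\mathsf H$ is replaced by $t^3(\sD\cA)$ and all others by $\hat X+\sD$. This sum has norm $O(N^{-1/2}\|P\|)$. If $P$ is invariant, the sum is a linear function of $\cA$ that commutes with conjugation. Its Haar average then vanishes, because $\bar\cA=0$.
\end{proof}

\subsection{Iteration}
Let $P$ have degree $d$ and no constant term. Then $\bar P$ is a combination of products of the $q_k$, with coefficients $O(\|\bar P\|)$. To see the bound, take orthonormal real vectors $v_1,\dots,v_d$ with entries $O(N^{-1/2})$, and evaluate at $\hat X=\sum_jy_jv_jv_j^*$ with $|y_j|\le1$. The entries of $X$ are then bounded, so $|\bar P|\lesssim\|\bar P\|$. On the other hand, $q_k=\frac\beta2\sum_jy_j^k$, and the products of these power sums of degree at most $d$ are linearly independent.

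Let $\bar P(V)$ be the transport polynomial obtained by substituting $V_k$ for $q_k$. Apply \eqref{Tid}, and then remove the factors $q_k$ one at a time by Lemma \ref{transport}. This gives
\begin{equation}\label{round}
\langle P,F_\varphi\rangle\simeq\rho_{n,t}(\bar P(V)\varphi)+\langle\sT_\cL P,F_\varphi\rangle+\sum_i\gamma_i\langle\sR_{k_i}P_i,F_{w_i\varphi}\rangle .
\end{equation}
The sum has boundedly many terms, $\gamma_i=O(\|\bar P\|)$, the $P_i$ are products of the $q_k$, and the $w_i$ are words in the $V_k$. Products and words may be empty here.

The last two terms of \eqref{round} have the same form as the left side, with polynomials of norm $O(N^{-1/2}\|P\|)$. We iterate. The exponent in \eqref{apriori} does not depend on the degree, so after boundedly many rounds the remainders are negligible. We conclude that
\[
\langle P,F_\varphi\rangle=\rho_{n,t}(M[P]\varphi)+O(N^{-D}\|P\|),
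\]
where $M[P]$ is a transport polynomial of size $\|P\|$. Its coefficients are polynomials in $t$, and it can be taken the same for all $n\le n_0$. By \eqref{flow}, the choice $M_t=\sum_{r=3}^Lrt^{r-1}M[\cL_r]$ gives the equation in Theorem \ref{evolution}.

\subsection{The leading terms}
Write $\sim$ for equality up to a transport polynomial of size $1/N$. From \eqref{round} we read off
\begin{alignat}{2}
M[P]&\sim\bar P(V)&&\text{if }\|P\|\lesssim N^{-1/2},\label{small}\\
M[P]&\sim\bar P(V)+t^3\,\overline{\cA P}(V)\qquad&&\text{if }\|P\|\lesssim1 .\label{orderone}
\end{alignat}
For \eqref{orderone}, apply \eqref{small} to the remainders in \eqref{round}. The terms $\sR_{k_i}P_i$ drop out by Lemma \ref{transport}, and $\overline{\sT_\cL P}=t^3\overline{\cA P}+O(1/N)$ by \eqref{Tbound}, \eqref{Tavg} and \eqref{A}.

We now treat each $\cL_r$. For $r\ge6$ the norm is $O(1/N)$. For $r=5$, the off-diagonal part has average zero and the diagonal part has norm $O(N^{-3/2})$, so $M[\cL_5]\sim0$. The parity rule gives $\overline{\cA\cL_4}=0$, so $M[\cL_4]\sim\bar\cL_4(V)$. The diagonal part of $\cL_3$ has norm $O(N^{-1/2})$ and contributes $\bar\cL_3(V)$.

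It remains to show that $M[\cA]\sim0$. Since $\bar\cA=0$, the first round replaces $\cA$ by
\[
\sT_\cL\cA=t^3\,\sT_\cA\cA+\sT_{\cL-t^3\cA}\cA .
\]
The two terms have norms $O(1)$ and $O(N^{-1/2})$. By \eqref{small}, \eqref{orderone} and \eqref{Tavg},
\[
M[\cA]\sim\Big(\overline{\cA\cL}+\frac{t^6}2\,\overline{\cA^3}\Big)(V).
\]
By the parity rule, a monomial of $\cA\cL$ survives only if both factors involve the same pair of indices. These monomials have total norm $O(N^{2-3})$. A monomial of $\cA^3$ survives only if the three pairs form a triangle, and these have total norm $O(N^{3-9/2})$. So $M[\cA]\sim0$.

Finally we compute $\bar\cL_3$ and $\bar\cL_4$. Let $v$ be a uniform unit vector. Wick's formula gives, up to $O(1/N)$ in norm,
\[
\overline{X_{aa}^3}=\E(v^*Xv)^3=q_1^3+3q_1q_2+2q_3 .
\]
For $a\ne b$, first averaging over the second column of the Haar matrix gives, to the same precision,
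\[
\overline{|X_{ab}|^4}=\frac{1+2/\beta}{N^2}\,\E\big(v^*X^2v-(v^*Xv)^2\big)^2=\Big(1+\frac2\beta\Big)\frac{\beta^2}4\,(q_2^2+q_4).
\]
For $a<b$, the coefficient of $|X_{ab}|^4$ in $\cL_4$ is $\E|H_{ab}|^4-(1+2/\beta)N^{-2}$, multiplied by $2/3$ if $\beta=1$ and by $1/4$ if $\beta=2$. The other off-diagonal monomials average to zero over diagonal phases, and the diagonal part has norm $O(1/N)$. Hence
\[
\bar\cL_3=\frac{s_3}6(q_1^3+3q_1q_2+2q_3)+O(1/N),\qquad\bar\cL_4=\frac{s_4}4(q_2^2+q_4)+O(1/N).
\]
This shows that $M_t\sim(\partial_t\Lambda_t)(V)$, and Theorem \ref{evolution} is proved. \qed

\section{Correlation functions: proof of Theorems \ref{main} and \ref{rate}}\label{secmain}

Fix a compact interval $I'\subset(-2,2)$ containing $I$ in its interior. A \emph{symbol} is a smooth function on $I'$ or $I'^2$ each of whose derivatives is bounded uniformly in $N$ and $t$. A \emph{wave} is a sum $\sum_{j,l\in\{-1,0,1\}}a_{jl}\,e^{2\ii(j\Phi+l\tilde\Phi)}$ whose amplitudes $a_{jl}$ are symbols. Functions defined on $I'$ or $I'^2$ are cut off smoothly away from $I$. This changes their action on test functions at $E$ by less than any power of $1/N$.

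Our approximation to $\rho_1$ is
\begin{equation}\label{sigma}
\sigma=-\frac{\Psi'}\pi+\sum_{j=\pm1}\sigma_je^{2\ii j\Phi},\qquad\sigma_j=-\mathbf 1_{\beta=2}\,\frac{e^{\Lambda(jz)}}{2\pi\kappa^2}.
\end{equation}

Given a fixed $B>0$, let $\chi$ have an even Fourier transform $\hat\chi\in C_c^\infty([-2B,2B])$ that equals $1$ on $[-B,B]$. Put $R=N^{1/20}$ and
\[
\varphi_a(x)=\varphi(e^{-a/N}x),\qquad\varphi^\flat=\int_{-R}^R\chi(a)\,\varphi_a\dd a .
\]
The next two propositions are proved in Sections \ref{sechigh} and \ref{secgauss}.

\begin{proposition}\label{high}
Fix $n$ and $D$. If $B$ is large enough, then $\rho_n(\varphi-\varphi^\flat)=O(N^{-D})$ for all test functions at $E\in I^n$. The same holds for $\rho_1\otimes\rho_1$.
\end{proposition}

\begin{proposition}\label{gauss}
For the GOE and GUE we have $\rho_1=\sigma+O(1/N)$ on $I'$ and $p=\Upsilon_\beta+O(1/\Delta)$ on $I'^2$, and Theorem \ref{rate} holds.
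\end{proposition}

From now on $M_t$ is given by Theorem \ref{evolution} with $D=10$.

\subsection{Stability}

\begin{lemma}\label{stability}
Let $\nu_t$ be distributions, continuous in $t\in[0,1]$ and continuously differentiable on $[0,1)$, with $\nu_t=O_E(N^C)$. Let $\varepsilon\ge N^{-2}$. Suppose that
\[
\nu_0=O_E(\varepsilon),\qquad\partial_t\nu_t-M_t^*\nu_t=O_E(\varepsilon),
\]
and that, for some fixed $B$, $\nu_1(\varphi-\varphi^\flat)=O(\varepsilon)$ for all test functions at $E$. Then $\nu_1=O_E(\varepsilon)$.
\end{lemma}
\begin{proof}
Use the coordinates $v=N(x-E)$, with Fourier variable $\vartheta$. Let $\mathcal F$ be the space of Schwartz functions whose Fourier transform is supported in the slab $|E\cdot\vartheta|\le2B$. Differential operators with polynomial coefficients preserve $\mathcal F$.

In these coordinates $\varphi_a$ corresponds to $f(e^{-a/N}v+N(e^{-a/N}-1)E)$. For $|a|\le R$, Taylor's formula writes this as a finite combination, with bounded coefficients, of the functions $a^jv^\alpha(\partial^{\alpha'}f)(v-aE)$. The error is as small a power of $1/N$ as we like, in any fixed seminorm. Integrating against $\chi$ shows that $\varphi^\flat$ corresponds, up to a negligible error, to some $g\in\mathcal F$ with bounded seminorms.

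Freezing coefficients at $E$, we write $M_t=L_t+N^{-1/2}\mathcal R_t$. Here $\mathcal R_t$ is a differential operator with bounded polynomial coefficients, and $L_t$ is the Fourier multiplier
\[
t^3s_4\Big(-(E\cdot\vartheta)^2+\ii\sum_jU_3(E_j)\vartheta_j\Big).
\]
Its real part is bounded on the slab. Hence $\exp\int_{t}^{t'}L$ acts boundedly on $\mathcal F$, whatever the sign of $s_4$. We can therefore solve successively in $\mathcal F$ the equations
\[
(\partial_t+L_t)g_t^{(0)}=0,\quad g_1^{(0)}=g,\qquad(\partial_t+L_t)g_t^{(j)}=-\mathcal R_tg_t^{(j-1)},\quad g_1^{(j)}=0 .
\]
The sum $g_t=\sum_{j\le m}N^{-j/2}g_t^{(j)}$ has bounded seminorms and satisfies $(\partial_t+M_t)g_t=O(N^{-(m+1)/2})$. For $m$ large, the pairing of $\nu_t$ with the corresponding test function has derivative $O(\varepsilon)$, and it is $O(\varepsilon)$ at $t=0$. So $\nu_1(\varphi^\flat)=O(\varepsilon)$.
\end{proof}

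We check the frequency condition for the explicit functions in Section \ref{conclusion}.

\subsection{The one-point function and the source term}
Put $\sm=\partial_t\Lambda_t$. Since $\Phi'=-N\sin\theta$, we have, up to $N^{-1}$ times a symbol in the amplitude,
\begin{equation}\label{rules}
V_k^*\Big(-\frac{\Psi_t'}\pi\Big)=\frac{k\cos k\theta}{\pi\kappa},\qquad V_k^*\big(ae^{2\ii j\Phi}\big)=2\ii j\sin(k\theta)\,ae^{2\ii j\Phi}
\end{equation}
for any symbol $a$. In particular, every non-empty word maps $\sigma_t$ to a wave. Also $\partial_t\Psi_t=\sum_k\partial_k\sm(0)\sin k\theta$. It follows that
\begin{equation}\label{res1}
\partial_t\sigma_t-M_t^*\sigma_t=O(1/N).
\end{equation}

For a distribution $\rho$ on $\R$, define
\[
\mathcal S[\rho]=M_t^*(\rho\otimes\rho)-M_t^*\rho\otimes\rho-\rho\otimes M_t^*\rho .
\]
Theorem \ref{evolution} for $n=1,2$ gives
\begin{equation}\label{peq}
\partial_tp_t=M_t^*p_t+\mathcal S[\rho_{1,t}]+O_E(N^{-2}).
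\end{equation}
By the Leibniz rule, $\mathcal S[\rho]$ is a combination of terms $w^*\rho\otimes w'^*\rho$ in which both words are non-empty. So $\mathcal S[\sigma_t]$ is a wave. By \eqref{rules}, its amplitudes are, up to $N^{-1}$ times symbols,
\begin{gather*}
\mathcal S_{00}=\frac{\partial_t\Theta_t}{\pi^2\kappa\tilde\kappa},\qquad
\mathcal S_{j0}=\sigma_j\,\frac{\tilde c\cdot(\nabla\sm(jz)-\nabla\sm(0))}{\pi\tilde\kappa},\\
\mathcal S_{jl}=\sigma_j\tilde\sigma_l\big(\sm(jz+l\tilde z)-\sm(jz)-\sm(l\tilde z)\big),
\end{gather*}
for $j,l=\pm1$, and symmetrically for $\mathcal S_{0l}$. Here $\sigma_j$ is taken at time $t$.

In the next two subsections we prove that, on $I'^2$,
\begin{equation}\label{res2}
\Upsilon_{\beta,t}=O(N^2),\qquad\partial_t\Upsilon_{\beta,t}-M_t^*\Upsilon_{\beta,t}-\mathcal S[\sigma_t]=O(1/\Delta).
\end{equation}
We use the identities $d_+d_-=y-x$ and $d_+^2-d_-^2=\kappa\tilde\kappa$.

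\subsection{The complex Hermitian case}
Write $\Upsilon_{2,t}=\sum A_{jl}e^{2\ii(j\Phi+l\tilde\Phi)}$, with amplitudes read off from \eqref{Upsilon}. Differentiating them in $t$ gives
\begin{equation}\label{ode}
\partial_tA_{jl}=\sm(jz+l\tilde z)A_{jl}+\mathcal S_{jl}.
\end{equation}
The function $(x-y)^2\Upsilon_{2,t}$ is a symmetric wave. On the diagonal, its amplitudes with $j+l\ne0$ vanish. Those with $j+l=0$ equal the constants $1/(4\pi^2)$, $-1/(2\pi^2)$, $1/(4\pi^2)$. So this wave vanishes on the diagonal, and by symmetry it does so to second order. Hence $\Upsilon_{2,t}$ is smooth and $O(N^2)$.

With $U=U_{k-1}$ we have
\[
(x-y)^2\,V_k^*\,(x-y)^{-2}=-\frac1N\Big(U(x)\partial_x+U(y)\partial_y+U'(x)+U'(y)-2\frac{U(x)-U(y)}{x-y}\Big).
\]
This operator maps waves to waves. To leading order it multiplies the $(j,l)$ amplitude by $2\ii(j\sin k\theta+l\sin k\tilde\theta)$. It is tangent to the diagonal, where its zeroth-order coefficient vanishes. Therefore every non-empty word maps $(x-y)^2\Upsilon_{2,t}$ to a wave all of whose amplitudes vanish on the diagonal. The waves $(x-y)^2\partial_t\Upsilon_{2,t}$ and $(x-y)^2\mathcal S[\sigma_t]$ have the same property.

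By \eqref{ode}, the residual in \eqref{res2} multiplied by $(x-y)^2$ is $N^{-1}$ times a wave. We have just seen that the amplitudes of this wave vanish on the diagonal. So the residual equals $r/(N(x-y))$ for some wave $r$. The residual is symmetric, so $r$ is antisymmetric and $|r|\lesssim\min(1,N|x-y|)$. This proves \eqref{res2}.

\subsection{The real symmetric case}
Define
\begin{equation}\label{Pi}
\Pi[\Psi]=\frac{\Psi'(x)\Psi'(y)}{(\Psi-\tilde\Psi)^2}=\frac1{(x-y)^2}+\partial_x\partial_y\log\frac{\tilde\Psi-\Psi}{N(x-y)},
\end{equation}
and $\mathcal Y[\Psi]=\Pi[\Psi]\,u^2Y_1(u)$, where $u=(\Psi-\tilde\Psi)/\pi$. Then
\[
\Upsilon_{1,t}=\mathcal Y[\Psi_t]+\frac1{\pi^2}\Big(\Pi[\Psi_t]-\frac{d_-^{-2}+d_+^{-2}-\Theta_t}{\kappa\tilde\kappa}\Big).
\]
By \eqref{Pi}, the second term is a symbol, and its time derivative is $\mathcal S_{00}+O(1/N)$. Its image under $M_t^*$ is $O(1/N)$. The first term is $O(N^2)$. It remains to show that $(\partial_t-M_t^*)\mathcal Y[\Psi_t]=O(1/\Delta)$.

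Let $\delta^m$ denote an $m$th derivative with respect to $\Psi$, in directions given by symbols. By \eqref{Pi}, $\delta^m\Pi=O(N^{-m})$ for $m\ge1$. Also $\Pi=O(N^2/u^2)$, $\delta u=O(|u|/N)$ and $\delta^2u=0$. By \eqref{Y1}, the function $u^2Y_1(u)$ is bounded, and each of its derivatives is $O(u^{-2})$ for $|u|\ge1$. Near zero it is $u^2$ times a smooth function of $|u|$. Since $\Delta\asymp1+|u|$, these bounds give
\begin{equation}\label{variation}
\delta^m\mathcal Y=O\big(N^{2-m}\Delta^{m-4}+N^{-1}\big),\qquad m\ge1 .
\end{equation}

The density $\mathcal Y[\Psi]\dd x\dd y$ is covariant under a simultaneous change of the variables $x$ and $y$. Therefore
\[
V_k^*\mathcal Y=\delta\mathcal Y(h_k),\qquad h_k=-N^{-1}U_{k-1}\Psi_t'=\sin k\theta+N^{-1}\cdot\text{symbol}.
\]
No boundary terms arise at $x=y$, since $V_k$ is tangent to the diagonal. Applying $V_j^*$ to a variation either adds the direction $h_j$, or replaces one of its directions $h$ by $-N^{-1}U_{j-1}h'$. So a word of length at least two produces variations of order $m\ge2$, and first variations multiplied by $O(1/N)$. By \eqref{variation} and $\Delta\lesssim N$, all these terms are $O(1/\Delta)$. The words of length one give
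\[
\delta\mathcal Y\Big(\sum_k\partial_k\sm(0)\sin k\theta\Big)+O(1/\Delta)=\partial_t\mathcal Y[\Psi_t]+O(1/\Delta).
\]
This proves \eqref{res2}.

\subsection{Conclusion}\label{conclusion}
We first check that, for $B$ large, $\sigma$ and $\Upsilon_\beta$ give $O(N^{-2})$ when tested against $\varphi-\varphi^\flat$. We treat $\Upsilon_\beta$; the case of $\sigma$ is simpler. The strip $|x-y|\le N^{-10}$ is negligible by \eqref{res2}. Near any point outside it, $\Upsilon_\beta$ is a finite sum of terms $Ae^{2\ii(j\Phi+l\tilde\Phi)}$ with $|(x\partial_x+y\partial_y)^mA|\le C_mN^{20}$ for all $m$. For $\beta=1$ and $|u|\ge1$ this uses \eqref{Y1}.

By Taylor's formula, for $|a|\le R$ the function $e^{2a/N}\Upsilon_\beta(e^{a/N}x,e^{a/N}y)$ is therefore a finite sum of terms $e^{\ii\vartheta a}$ times polynomials in $a$, up to any power of $1/N$. The frequencies $\vartheta$ are bounded by an absolute constant. If $B$ exceeds this constant, then $\int\chi(a)a^me^{\ii\vartheta a}\dd a=\mathbf 1_{m=0}$, and the claim follows.

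\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{stability} to $\rho_{1,t}-\sigma_t$ with $\varepsilon=1/N$. Its hypotheses follow from Theorem \ref{evolution}, \eqref{res1}, Propositions \ref{high} and \ref{gauss}, and the claim just proved. We get $\rho_1=\sigma+O_E(1/N)$ for every Wigner matrix, and in particular for every $H_t$. Since non-empty words map $\sigma_t$ to bounded functions,
\[
\mathcal S[\rho_{1,t}]=\mathcal S[\sigma_t]+O_E(1/N).
\]

Now let $E\in I^2$ and $\varepsilon=(1+N|E_1-E_2|)^{-1}$. Then $1/\Delta=O_E(\varepsilon)$ and $1/N\lesssim\varepsilon$. By \eqref{peq}, \eqref{res2}, the two propositions and the claim, Lemma \ref{stability} applies to $p_t-\Upsilon_{\beta,t}$. It gives $p=\Upsilon_\beta+O_E(\varepsilon)$.

Finally, a partition of unity on the scale $1/N$ splits the function $\varphi$ of the theorem into pieces. Each piece is $N^{-2}$ times a test function at a point of the support, with bounded seminorms. Summing the errors gives the result.
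\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Work at the point $(E,\dots,E)$, and let $\rho^\infty(x)=(N\varrho(E))^n\rho_n^{\rm sine}(N\varrho(E)x)$. This function is $O(N^n)$ and invariant under simultaneous translations. On test functions at this point, $V_k$ is a multiple of the generator of such translations, up to $O(1/N)$. Similarly, $\varphi_a$ is a translate of $\varphi$ up to $O((1+|a|)^C/N)$. Hence $M_t^*\rho^\infty=O_E(N^{n-1})$ and $\rho^\infty(\varphi-\varphi^\flat)=O(N^{n-1})$. By Theorem \ref{evolution} and the two propositions, Lemma \ref{stability} applies to $\rho_{n,t}-\rho^\infty$ with $\varepsilon=N^{n-1}$.
\end{proof}

\section{High frequencies: proof of Proposition \ref{high}}\label{sechigh}

\emph{Step 1: extrapolation.} Put $P_0=1$ and $P_{j+1}=\partial_tP_j+P_j\,\partial_t\cL$, so that $\|P_j\|\lesssim N^{j/2}$. By \eqref{flow} and \eqref{apriori}, the functions $g_j(t)=\langle P_j,F_\varphi\rangle$ satisfy $g_j'\simeq g_{j+1}$ and $g_j=O(N^{n+1+j/2})$.

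Let $h=N^{-2/3}$. Integrating $m$ times shows that on $[1-mh,1]$ the function $g_0$ agrees with a polynomial of degree less than $m$, up to $O(N^{n+1-m/6}+N^{-D})$. For $m$ large this gives
\begin{equation}\label{richardson}
\rho_n=\sum_{j=1}^m(-1)^{j-1}\binom mj\rho_{n,1-jh}+O_E(N^{-D}).
\end{equation}
It therefore suffices to prove the proposition for $H_t$ with $1-t^2\ge h$. At negligible cost we may assume that $f$ is supported in $|v|\le R$.

\emph{Step 2: a complex shift.} Let $\eta=N^{-9/10}$. Choose a smooth even function $\zeta$ with values in $[0,1]$, equal to $1$ on $[-\eta,\eta]$ and to $0$ outside $[-N^{-4/5},N^{-4/5}]$, such that $|\zeta'(x)|\lesssim((|x|+\eta)\log N)^{-1}$. Write $\zeta[x,y]$ for its divided difference. For $|x|\le|y|$,
\begin{equation}\label{zeta}
|\zeta[x,y]|\lesssim(\log N)^{-1}(|x|+\eta)^{-1/4}(|y|+\eta)^{-3/4}.
\end{equation}
Put
\[
\xi(x)=x\Big(1-\prod_j\big(1-\zeta(x-E_j)\big)\Big),\qquad T_b(x)=x+b\,\xi(x).
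\]
For real $|b|\le2R/N$ we have $|b\xi'|\le1/2$, so $T_b$ is a diffeomorphism. It equals the dilation by $1+b$ within distance $\eta$ of each $E_j$. Hence $\varphi_a=\varphi\circ T_b^{-1}$, with $T_b^{-1}$ applied to each coordinate, for $b=e^{a/N}-1$ and $|a|\le R$.

Condition on $H$. The matrix $T_b^{-1}(H_t)$ then has the density
\[
\mathsf p_b(Z)=C\exp\Big(-\frac{\beta N\tr(Z+b\xi(Z)-tH)^2}{4(1-t^2)}\Big)\prod_i\big(1+b\xi'(\mu_i)\big)\prod_{i<j}\big(1+b\xi[\mu_i,\mu_j]\big)^\beta,
\]
where the $\mu_i$ are the eigenvalues of $Z$ and $C$ does not depend on $b$. This expression is entire in $b$. For $|\re b|\le2R/N$, taking the modulus of each factor gives
\[
|\mathsf p_b|\le\mathsf p_{\re b}\,\exp\big(C(\im b)^2\Sigma\big),\qquad\Sigma=\frac Nh\sum_i\xi(\mu_i)^2+\sum_{i,j}\xi[\mu_i,\mu_j]^2 .
\]

Let $\Omega$ be the set of $Z$ with $\|Z\|\le3$ for which every interval of length $\ell\ge\eta$ contains at most $2N\ell$ eigenvalues. On $\Omega$, by \eqref{zeta},
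\[
\frac\Sigma{N^2}\lesssim\frac{N^{-4/5}}h+\frac1{\log^2N}\iint_{|x|\le|y|\le5}\frac{\dd x\dd y}{(|x|+\eta)^{1/2}(|y|+\eta)^{3/2}}\lesssim\frac1{\log N}.
\]
For real $|b|\le 2R/N$, Proposition \ref{locallaw} shows that $T_b^{-1}(H_t)\in\Omega$ with probability $1-O(N^{-D'})$ for every fixed $D'$. Define the entire function
\[
g(a)=\E\int_\Omega F_\varphi(Z)\,\mathsf p_{e^{a/N}-1}(Z)\dd Z .
\]
Then $g(a)=\rho_{n,t}(\varphi_a)+O(N^{-D})$ for real $|a|\le R$. Moreover, $|g(a)|\lesssim N^{C_1}$ on the rectangle $|\re a|\le R$, $|\im a|\le\log N$, where $C_1$ does not depend on $B$.

\emph{Step 3: a contour integral.} Put
\[
k_+(a)=\frac1{2\pi\ii a}\int_0^\infty\hat\chi'(\vartheta)e^{\ii\vartheta a}\dd\vartheta,\qquad k_-(a)=k_+(-a).
\]
Then $k_++k_-=-\chi$, and $k_\pm$ has a simple pole at $0$ with residue $\mp1/(2\pi\ii)$. Let $\gamma_\pm$ run from $-R$ to $R$ along the upper and lower boundary of the rectangle. By Cauchy's theorem,
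\[
g(0)-\int_{-R}^R\chi\,g=\sum_\pm\int_{\gamma_\pm}k_\pm\,g .
\]
On $\gamma_\pm$ we have $|k_\pm(a)|\le C_m|a|^{-m}e^{-B|\im a|}$ for every $m$. The vertical sides are thus negligible, and the horizontal sides contribute $O(N^{C_1-B})$. Taking $B\ge C_1+D$ proves the claim for $\rho_n$.

For $\rho_1\otimes\rho_1$, use \eqref{richardson} in each factor. Then apply Steps 2 and 3 to two independent matrices, with the product of the two densities $\mathsf p_b$. \qed

\section{The Gaussian ensembles: proof of Proposition \ref{gauss}}\label{secgauss}

Let $\psi_k\propto\mathrm{He}_k(\sqrt Nx)e^{-Nx^2/4}$ be the orthonormal Hermite functions. They satisfy
\begin{gather}
\psi_k''=-N\big(k+\tfrac12-\tfrac14Nx^2\big)\psi_k,\label{hermiteode}\\
\psi_k'=\sqrt{kN}\,\psi_{k-1}-\tfrac12Nx\,\psi_k=\tfrac12\sqrt N\big(\sqrt k\,\psi_{k-1}-\sqrt{k+1}\,\psi_{k+1}\big).\label{ladder}
\end{gather}
We recall the exact formulas from \cite{Meh} and \cite[Chapter 3]{AGZ}. The GUE is determinantal with kernel
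\[
K(x,y)=\sum_{k<N}\psi_k(x)\psi_k(y)=\frac{\psi_N(x)\psi_{N-1}(y)-\psi_{N-1}(x)\psi_N(y)}{x-y}.
\]
For the GOE, put $I_k=\int\psi_k$ and
\begin{gather*}
\omega(y)=\frac N4\int\sgn(y-v)\psi_N(v)\dd v+\frac{\mathbf 1_{N\text{ odd}}}{I_{N-1}},\qquad S(x,y)=K(x,y)+\psi_{N-1}(x)\omega(y),\\
J(x,y)=\int_y^xS(v,y)\dd v-\frac12\sgn(x-y).
\end{gather*}
Then $\rho_1(x)=S(x,x)$, and for $x\ne y$,
\begin{equation}\label{pfaffian}
p=\partial_xJ\,\partial_yJ-J\,\partial_x\partial_yJ .
\end{equation}
In general, $\rho_n$ is a Pfaffian whose entries are values of $J$, $\partial_xJ$, $\partial_yJ$ and $\partial_x\partial_yJ$.

Put $\phi=\Phi+\frac\pi4-\frac\theta2$, which is $\Psi$ for the GOE, and $\phi_\pm=\phi\pm\tilde\phi$. We write $\mathcal W$ for any function $\re(a_-e^{\ii\phi_-}+a_+e^{\ii\phi_+})$ with symbols $a_\pm$. We omit errors that can be made smaller than any prescribed power of $1/N$, together with any fixed number of derivatives.

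\subsection{The complex Hermitian case}
The Liouville--Green expansion \cite[Chapter 10]{Olv} for \eqref{hermiteode}, started at $x=0$, gives $\psi_N=\im Z_N$ on $I'$, where
\[
Z_N=\gamma\,\mathsf k^{-1/2}\exp\Big(\frac{\ii\pi(N+1)}2-\ii\int_0^x\mathsf k\Big),\qquad\mathsf k=N\sqrt{1+\frac1{2N}-\frac{x^2}4}\,\big(1+N^{-2}\cdot\text{symbol}\big).
\]
For even $k\in\{N-1,N\}$, Stirling's formula gives $\psi_k(0)^2=\pi^{-1}\sqrt{N/(k+1/2)}\,(1+O(N^{-2}))$. Using $\psi_N'(0)=N\psi_{N-1}(0)$ for odd $N$, we find in both cases that $\pi\gamma^2/N=1+O(N^{-2})$.

By \eqref{ladder}, $\psi_{N-1}=\im Z_{N-1}$ with $Z_{N-1}=Z_N'/N+xZ_N/2$. With $b=(\pi\sin\theta)^{-1/2}$, and up to $N^{-1}$ times symbols in the amplitudes,
\[
Z_N=be^{\ii(\phi+\theta)},\qquad Z_{N-1}=be^{\ii\phi}.
\]
In addition, $\im(Z_N\bar Z_{N-1})=\gamma^2/N$ exactly.

Insert these expressions into the numerator of $K$. On the diagonal, the amplitude of $e^{\ii\phi_+}$ vanishes, and that of $e^{\ii\phi_-}$ is determined by $\im(Z_N\bar Z_{N-1})$. After we extract the factor $\pi\gamma^2/N$ from the leading term, the corrections are therefore divisible by $x-y$. The addition formulas then give
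\begin{equation}\label{K}
K=\frac{1+O(N^{-2})}{\pi\sqrt{\kappa\tilde\kappa}}\bigg[\frac{\sin(\Phi-\tilde\Phi)}{d_-}-\frac{\cos(\Phi+\tilde\Phi)}{d_+}\bigg]+\frac{\mathcal W}N,
\end{equation}
where the factor $1+O(N^{-2})$ is a constant. The bracket is $O(N/\Delta)$. Setting $x=y$ gives $\rho_1=\sigma+O(1/N)$. Squaring gives $p=-K^2=\Upsilon_2+O(1/\Delta)$.

\subsection{The real symmetric case}
Since $\omega'=N\psi_N/2$, repeated integration by parts gives
\begin{equation}\label{omega}
\omega=\frac b\kappa\cos(\phi+\theta)+\frac1N\re(ae^{\ii\phi})+\text{const}
\end{equation}
for a symbol $a$. We claim that the constant is negligible. It suffices to show that $\int g\omega$ is negligible for a fixed even bump function $g$ supported in $I'$.

For even $N$ this integral vanishes, because $\omega$ is odd. For odd $N$, \eqref{ladder} gives $\sqrt k\,I_{k-1}=\sqrt{k+1}\,I_{k+1}$, and then $\sum_{k<N}I_k\psi_k'=-\frac N2I_{N-1}\psi_N$. Hence $I_{N-1}\omega=1-\sum_{k<N}I_k\psi_k$, and
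\[
\int g\omega=\sum_{k\ge N}\frac{I_k}{I_{N-1}}\int g\psi_k .
\]
Here $0\le I_k\le I_{N-1}$. Repeated use of \eqref{hermiteode} gives $\int g\psi_k=O(k^{-D})$ for $k\ge N$ and every $D$. This proves the claim.

Adding \eqref{K} and $\psi_{N-1}(x)\omega(y)$, we find
\[
S=\frac{1+O(N^{-2})}{\pi\kappa^{1/2}\tilde\kappa^{3/2}}\bigg[\frac{d_+}{d_-}\sin\phi_-+\frac{d_-}{d_+}\sin\phi_+\bigg]+\frac{\mathcal W}N .
\]
In particular, $\rho_1=-\phi'/\pi+O(1/N)$. Define
\[
r_-=\frac{2d_+}{(\kappa\tilde\kappa)^{3/2}d_-}-\frac N{\Phi-\tilde\Phi},\qquad r_+=\frac{2d_-}{(\kappa\tilde\kappa)^{3/2}d_+}.
\]
The poles in $r_-$ cancel. So both functions are smooth, independent of $N$, and antisymmetric; in particular they are $O(|x-y|)$. Since $\partial_x\log((\Phi-\tilde\Phi)/\phi_-)$ is $N^{-1}$ times a symbol,
\[
S=-\big(1+O(N^{-2})\big)\frac{\phi'(x)}\pi\bigg[\frac{\sin\phi_-}{\phi_-}+\frac{r_-\sin\phi_-+r_+\sin\phi_+}N\bigg]+\frac{\mathcal W}N .
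\]

Let $x<y$, and put $\mathsf j(\alpha)=-\int_\alpha^\infty\frac{\sin v}{\pi v}\dd v$. We integrate $S$ from the diagonal, where $r_\pm$ vanish. Integration by parts gives
\begin{equation}\label{J}
-J=\mathsf j(\phi_-)-\frac{r_-\cos\phi_-+r_+\cos\phi_+}{\pi N}+O(N^{-2}),
\end{equation}
where each of $\partial_x$ and $\partial_y$ enlarges the error by at most a factor $O(N)$.

Insert \eqref{J} into \eqref{pfaffian}. The explicit terms in \eqref{J} are $O(1/\Delta)$, again with a factor $O(N)$ per derivative. So the error in \eqref{J} contributes $O(1/\Delta)$. The terms containing only $\mathsf j$ give exactly $\mathcal Y[\phi]$.

For $N|x-y|\le1$ all other terms are $O(1)$, as is $\Upsilon_1-\mathcal Y[\phi]$. For $N|x-y|\ge1$, each of the other terms contains a factor $r_\pm/N=O(\Delta/N^2)$ or a derivative of it. At a cost of $O(1/\Delta)$, we may therefore neglect derivatives falling on $r_\pm$, and replace $\mathsf j^{(m)}(\alpha)$ by $-\cos^{(m)}(\alpha)/(\pi\alpha)$. For constant $a_\pm$, the expression \eqref{pfaffian} evaluated on $a_-\cos\phi_-+a_+\cos\phi_+$ equals $\phi'(x)\phi'(y)(a_+^2-a_-^2)$. Hence
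\begin{align*}
p-\mathcal Y[\phi]&=\frac{\Phi'(x)\Phi'(y)}{\pi^2}\bigg[\frac{r_+^2}{N^2}-\Big(\frac{r_-}N+\frac1{\Phi-\tilde\Phi}\Big)^2+\frac1{(\Phi-\tilde\Phi)^2}\bigg]+O(1/\Delta)\\
&=\frac1{\pi^2}\Big(\Pi[\Phi]-\frac{d_-^{-2}+d_+^{-2}}{\kappa\tilde\kappa}\Big)+O(1/\Delta).
\end{align*}
By \eqref{Pi}, $\Pi[\Phi]=\Pi[\phi]+O(1/N)$. We conclude that $p=\Upsilon_1+O(1/\Delta)$.

Finally, write \eqref{K} and \eqref{J} in the coordinates $u=N\varrho(E)(x-E)$, $v=N\varrho(E)(y-E)$. The entries of the determinant or Pfaffian for $\rho_n$ then differ from their sine-kernel limits by $O((1+|u|+|v|)^C/N)$. Integrating against $f$ gives Theorem \ref{rate} for the Gaussian ensembles. \qed

\end{document}
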